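\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Def}{Def.}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newcommand{\Proof}{\noindent{\em Proof. }}
\newcommand{\QED}{\hfill\rule{2mm}{2.25mm}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title{Convergence of Asymptotically Flat Lorentzian Manifolds\\
to Minkowski Space as the ADM Energy Tends to Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study asymptotically flat space-times of dimension $(1,3)$ which
are foliated by maximal slices and satisfy the dominant and strong
energy conditions. We prove that on every scale which is large compared
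to the ADM energy $E$, the time separation, the causal relation and
the volume measure are close to those of Minkowski space. The estimate
is uniform in time and needs no bound on the curvature, the second
fundamental form, the isoperimetric constant or the topology. On each
slice, the exceptional events are enclosed by a surface of area
${\cal O}(E^2)$. In contrast to the Riemannian case, distances are
measured in the whole manifold, including the exceptional set.
\end{abstract}

\section{Introduction}
Let $(N,\ov g)$ be a time-oriented Lorentzian manifold of signature
$(-+++)$. Einstein's equations
\[ \ov{\Ric}-\tfrac12\,\ov s\,\ov g \;=\; 8\pi\,{\cal T} \]
relate its curvature to the energy-momentum tensor ${\cal T}$. We assume
the {\em dominant} and the {\em strong energy condition},
\begin{equation}\label{ec}
{\cal T}(u,v)\geq0 \qquad\text{and}\qquad \ov{\Ric}(u,u)\geq0
\end{equation}
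for all future-directed timelike vectors $u,v$. Both hold in vacuum,
for Maxwell and Yang-Mills fields, for Vlasov matter, and for perfect
fluids whose pressure lies between zero and the energy density.
Isolated systems will be described as follows.

\begin{Def}\label{defaf}
$N$ has an {\bf asymptotically flat maximal slicing} if
\[ N=I\times M\,,\qquad \ov g=-a^2\,dt^2+g_t\,, \]
where $I$ is an open interval, $M$ is a connected oriented
$3$-manifold, and the second fundamental form $h$ of every slice
$M_t=\{t\}\times M$ is trace-free. Moreover, the complement of a
compact subset of $M$ is diffeomorphic to the complement of a ball in
$\R^3$, and in these coordinates, for some $\sigma\in(\frac12,1]$ and
locally uniformly in $t$,
\[ |\partial^k(g_{ij}-\delta_{ij})|+|\partial^k(a-1)|={\cal O}(r^{-\sigma-k})
\quad(k\leq2),\qquad |\partial^kh|={\cal O}(r^{-1-\sigma-k})\quad(k\leq1). \]
The scalar curvature of each slice is required to be integrable.
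\end{Def}

\begin{Def}
The {\bf ADM energy} is the $t$-independent number
\[ E=\frac1{16\pi}\lim_{r\to\infty}\sum_{i,j}\int_{S_r}
(\partial_jg_{ij}-\partial_ig_{jj})\,d\Omega^i\,. \]
We write $p\leq q$ if $p=q$ or if a future-directed causal curve leads
from $p$ to $q$. The {\bf time separation} $\tau(p,q)$ is the supremum
of the proper times of these curves, and is zero if there are none. The
set $J(p,q)=\{z:p\leq z\leq q\}$ is a {\bf causal diamond}. In
Minkowski space $\R^{1,3}$ we write $\tau_0$ and $J_0$.
\end{Def}

By the positive energy theorem~\cite{SY,W}, $E>0$ unless $N$ is a slab
in Minkowski space, a case which we exclude from now on. Finster and
Kraus~\cite{FK} asked in what sense space-time becomes flat as
$E\to0$. Extending~\cite{BF}, they bounded the $L^2$-norm of the
curvature along one slice, outside a small set, in terms of $E$, the
isoperimetric constant, and norms of $h$, of the curvature and of their
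derivatives. For a single Riemannian slice the question is now well
understood. Dong and Song~\cite{DS} proved the conjecture of Huisken
and Ilmanen~\cite{HI} that the slice converges to $\R^3$ once a region
of small boundary area is cut out. Wang and Zhang~\cite{WZ} extended
this to all dimensions. For spherically symmetric data with general
second fundamental form see~\cite{BKS}. In~\cite{DS,WZ}, distances must
be measured along curves which avoid the excised region, because a thin
wormhole joins distant points at arbitrarily small cost in energy
(compare also the drawstrings of~\cite{KX}). Such shortcuts have been
excluded under additional curvature bounds~\cite{KKL,DS2}.

None of these results describes what happens away from the given
slice. Notions of convergence for space-times have been developed
in~\cite{MS,SS}, in the second case with this problem in view. The
nonlinear stability theorems for Minkowski space do control the
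evolution (see~\cite{CK} and the survey~\cite{Sh}), but they require
smallness of weighted curvature norms. Small energy, on the other hand,
is compatible with arbitrarily large curvature and with black holes.
Our main result controls the four-dimensional geometry by $E$ alone.

\begin{Thm}\label{main}
There are a numerical constant $C$ and, for every $\eps>0$, a number
$\delta(\eps)>0$ with the following property. Every space-time with an
asymptotically flat maximal slicing which satisfies~\eqref{ec} contains
an open set $G$ such that, for all $\eps>0$:
\begin{itemize}
\item[(a)] For every $t\in I$, the set $M_t\setminus G$ lies in a
compact set whose boundary has area at most $CE^2$.
\item[(b)] Let $p,q\in G$, $p\leq q$ and $T=t(q)-t(p)$. Suppose that
$E\leq\delta T$ and $[t(p)-T,t(q)+T]\subset I$. Then there is a Borel map
$X=(t,x):J(p,q)\cap G\to\R^{1,3}$ such that for all $z,z'$ in its domain
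\begin{gather}
\bigl|\tau(z,z')-\tau_0(X(z),X(z'))\bigr|\leq\eps T\,,\label{m1}\\
z\leq z'\quad\Longrightarrow\quad|x(z)-x(z')|\leq t(z')-t(z)+\eps T\,.\label{m2}
\end{gather}
Moreover, for all $\varphi:\R^{1,3}\to[-1,1]$ with Euclidean Lipschitz
constant at most $1/T$,
\begin{equation}\label{m3}
\vol\bigl(J(p,q)\setminus G\bigr)+
\left|\int_{J(p,q)\cap G}\varphi\circ X\,d\!\vol
-\int_{J_0(X(p),X(q))}\varphi\,\right|\leq\eps T^4\,.
\end{equation}
\item[(c)] If $p\in G$, $E\leq\delta T$ and $t(p)+T\in I$, there is
$q\in G\cap M_{t(p)+T}$ with $\tau(p,q)\geq(1-\eps)T$. The same holds
towards the past.
\end{itemize}
\end{Thm}

Here $\tau$, $\leq$ and $J$ refer to all of $N$. Thus the exceptional
set provides no shortcuts, and it adds almost no volume to the
diamonds, although its own volume may be arbitrarily large. For
instance, in the situation of (b),
\[ \Bigl|\vol J(p,q)-\frac\pi{24}\,\tau(p,q)^4\Bigr|\leq2\eps\,T^4\,. \]
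If $I=\R$ and $E_j\to0$, then by (b) and (c) the sets $G_j$ converge to
Minkowski space around arbitrary base points, both in the
Gromov-Hausdorff sense for the time separation (cf.~\cite{MS}) and in
measure. Being scale invariant, the theorem also applies to a fixed
space-time of large energy, at arbitrarily late times.

The existence of the slicing is a hypothesis. Some condition of this
kind is needed to prevent $N$ from being a thin neighborhood of one
slice; for existence results see~\cite{Ba,CK}. We do not assume that
the slicing covers the maximal development, or that the latter is
complete. The strong energy condition is essential for our method, and
$\delta(\eps)$ is not explicit.

The proof starts from Witten's identity, which bounds the derivative of
the unit normal of the slices in an integral sense. A segment
inequality then shows that along most maximizing geodesics the Lorentz
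factor is almost constant. Consequently, $\sqrt{T^2-\tau^2}$ behaves
like a distance function between two slices, and a volume comparison
identifies it with the Euclidean distance. The main difficulty is that
the good regions of different slices are a priori unrelated. We connect
them by a dichotomy and a continuity argument starting at spatial
infinity. Segment inequalities and the use of volume to prove almost
rigidity go back to Cheeger and Colding~\cite{CC}; for Lorentzian
volume and segment estimates see~\cite{TG,GKOS}. A continuity argument
from infinity is also used, on a single slice, in~\cite{DS2}.

\section{Basic Facts about Maximal Slicings and the Time Separation}
Our hypotheses are invariant under rescaling and time reversal, and we
use both freely. The letter $C$ denotes numerical constants. We let
$\nu=a^{-1}\partial_t$, while $\nabla$, $\Delta$ and the scalar
curvature $R$ refer to the slices. As the slices are maximal, their
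volume measure $\mu$ is independent of $t$, and
$d\!\vol=a\,d\mu\,dt$. The Gauss equation and the lapse equation read
\[ R=|h|^2+16\pi{\cal T}(\nu,\nu)\,,\qquad
\Delta a=Va\quad\text{with}\quad V=|h|^2+\ov{\Ric}(\nu,\nu)\,. \]
In an orthonormal frame with $e_0=\nu$ we have
$\ov{\Ric}(\nu,\nu)=4\pi\sum_{\alpha=0}^3{\cal T}(e_\alpha,e_\alpha)$.
Hence~\eqref{ec} and the maximum principle give
\begin{equation}\label{V}
|h|^2\leq V\leq R\,,\qquad 0<a\leq1\,.
\end{equation}
Thus causal curves have speed at most one with respect to $g_t$. It
follows that the slices are Cauchy surfaces and that
$\tau(p,q)\leq t(q)-t(p)$ for $p\leq q$. The function $\tau$ is
continuous, is realized by geodesics, and satisfies the reverse
triangle inequality $\tau(p,q)\geq\tau(p,z)+\tau(z,q)$ for
$p\leq z\leq q$, see~\cite{BEE}. On $\{\tau>0\}$ it is locally
semiconvex, hence locally Lipschitz~\cite{Mc}.

A {\bf $(\delta,r)$-chart} on $M_t$ is a diffeomorphism $x$ from a
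closed region $\Omega\subset M_t$ with smooth boundary onto a closed
region of $\R^3$, both with relatively compact complement, such that
\[ |x^*g_{\R^3}-g_t|\leq\delta\,,\qquad
\text{Area}(\partial\Omega)\leq\delta r^2\,. \]
We use the following result of Dong and Song~\cite[Proposition~3.5]{DS},
which holds on every complete asymptotically flat $3$-manifold with
$R\geq0$.

\begin{Thm}\label{ds}
For every small $\delta>0$ there is $C(\delta)$ such that each slice has a
$(\delta,r)$-chart for all $r\geq C(\delta)E$.
\end{Thm}

By the isoperimetric inequality, $\R^3\setminus x(\Omega)$ has volume
at most $C(\delta r^2)^{3/2}$. For a function $\phi$ on $M_t$ we set
$\tilde\phi=\phi\circ x^{-1}$, extended by zero. If $\phi$ is bounded
and locally Lipschitz, then $\tilde\phi\in BV_{\rm loc}(\R^3)$, and the
singular part of $D\tilde\phi$ has mass at most
$C\delta r^2\sup|\phi|$.

The tangent of a timelike geodesic $c(s)$, parametrized by proper time,
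can be written as $c'=w\,(\nu+v)$ with $v$ tangent to the slice and
$w=(1-|v|^2)^{-1/2}$. We call $w$ the {\bf Lorentz factor}.

Let $t_0<t_1$, and let $S\subset M_{t_0}$ be either the whole slice or a
locally finite set. We put
\[ f=\tau(S,\cdot)=\sup_{p\in S}\tau(p,\cdot)\,,\qquad
W=\sqrt{1+|\nabla f|^2}\,. \]
The function $f$ is locally Lipschitz where it is positive.

\begin{Lemma}\label{comp}
For almost every $q\in M_{t_1}$ with $f(q)>0$, there is a unique
maximizing geodesic $c_q$ from $S$ to $q$, the function $f$ is smooth
near $q$, and $W(q)=\nu f(q)$ is the final Lorentz factor of $c_q$.
For a Borel set $B$ of such points the following hold.
\begin{itemize}
\item[(i)] If $S=M_{t_0}$, then $\int_BW\,d\mu\leq\mu\{c_q(0):q\in B\}$.
\item[(ii)] If $S$ is a point and $c_q'(0)=w_q(\nu+v_q)$, then
$\int_BWf^{-3}w_q^{-4}\,d\mu\leq|\{v_q:q\in B\}|$.
\item[(iii)] If $S$ is locally finite and $F:N\to[0,\infty]$ is Borel, then
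\[ \int_BW(q)\int_{f(q)/2}^{f(q)}F(c_q(s))\,ds\,d\mu(q)
\leq8\int_{[t_0,t_1]\times M}F\,d\!\vol\,. \]
\item[(iv)] If $S$ is a point, then on $M_{t_1}\cap\{f>0\}$, as distributions,
\[ \dv\frac{\nabla f}W\geq-\frac3{fW}-|h|\,. \]
\end{itemize}
\end{Lemma}
\Proof If two maximizers end at $q$, their tangents have different
projections to $M_{t_1}$, so that $f|_{M_{t_1}}$ is not differentiable
at $q$. A focal point on $M_{t_1}$ is a critical value of the map which
sends a geodesic issuing from $S$ to its intersection with $M_{t_1}$.
By the theorems of Rademacher and Sard, the cut locus therefore meets
$M_{t_1}$ in a null set. This gives the first statement.

Parametrize the geodesics by $(M_{t_0},\mu)$ or by the unit hyperboloids
at the points of $S$, and denote the measure on the parameter space by
$d\omega$. On a hyperboloid, $d\omega=w^4\,d^3v$. Let $\jmath(s)$ be the
transversal Jacobian of the congruence, so that
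$d\!\vol=\jmath(s)\,ds\,d\omega$ and $W\,d\mu=\jmath(f)\,d\omega$. By
the Raychaudhuri equation and~\eqref{ec}, $\jmath\leq1$ for the maximal
slice, whereas for a point $\jmath(s)/s^3$ is nonincreasing with initial
value one. This gives (i) and (ii). It also gives (iii), since distinct
maximizers do not meet at interior points.

Likewise $\Box f\geq-3/f$ if $S$ is a point. The space-time Hessian of
$f$ annihilates the gradient of $f$, and therefore
\[ \Box f=\Bigl(g^{ij}-\frac{\nabla^if\,\nabla^jf}{W^2}\Bigr)
\bigl(\nabla_i\nabla_jf\pm Wh_{ij}\bigr)
\leq W\dv\frac{\nabla f}W+W|h|\,, \]
where the sign depends on the convention for $h$. So (iv) holds almost
everywhere. By semiconvexity, the left side of (iv) is locally bounded
below for mollifications of $f$, and it converges almost everywhere.
Fatou's lemma yields the distributional inequality. \QED

\section{A-priori Estimates for the Lapse and the Proper Time}
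The first two estimates hold on the whole slice.

\begin{Lemma}\label{lapse}
On every slice,
$\int_M Va\,d\mu\leq16\pi E$ and $\int_M|\nabla a|^2\,d\mu\leq16\pi E$.
\end{Lemma}
\Proof Let $\psi$ be a harmonic spinor on $(M,g_t)$ which is asymptotic
to a constant spinor of norm one. Witten's identity~\cite{W,PT} states
that $\int(|\nabla\psi|^2+\frac14R|\psi|^2)=4\pi E$. Since $\Delta a=Va$,
the function $a$ minimizes $\int(|\nabla\phi|^2+V\phi^2)$ among all
$\phi$ with $\phi-1\in L^6$ and $\nabla\phi\in L^2$. The minimum is the
flux of $\nabla a$ at infinity, which equals $\int Va$. We compare with
$\phi=|\psi|$ and use Kato's inequality and~\eqref{V}. \QED

In particular, the function $F=|h|^2+|\nabla a|^2/a$ satisfies
\begin{equation}\label{F}
\int_{[t_0,t_0+T]\times M}F\,d\!\vol\leq32\pi ET\,.
\end{equation}

\begin{Lemma}\label{vert}
Let $[0,T]\subset I$, $f_0=\tau(M_0,\cdot)$ and
$W_0=\sqrt{1+|\nabla f_0|^2}$. Then
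\[ \int_{M_T}(W_0-1)\,d\mu\leq8\pi ET^2\,. \]
\end{Lemma}
\Proof In the asymptotic coordinates, a timelike geodesic with position
$y$ and spatial momentum $k$ obeys
\[ \frac{dy^i}{dt}=\frac aw\,g^{ij}k_j\,,\qquad
\frac{dk_i}{dt}=-w\,\partial_ia-\frac a{2w}\,\partial_ig^{jl}\,k_jk_l\,,
\qquad w=\sqrt{1+|k|_g^2}\,. \]
Hence the geodesic normal to $M_0$ at a distant point $y$ meets $M_T$ at
\[ y-\xi(y)+{\cal O}(|y|^{-1-2\sigma})\,,\qquad
\xi(y)=\int_0^T(T-t)\,\partial a(t,y)\,dt\,. \]
Here $\xi={\cal O}(|y|^{-1-\sigma})$ and
$\partial\xi={\cal O}(|y|^{-2-\sigma})$. Let $K_r\subset M$ be the
region enclosed by the coordinate sphere $S_r$, and let $\hat y=y/|y|$.
If a maximizer from a distant point $y$ ends in $K_r$, then
$|y|\leq r+\xi(r\hat y)\cdot\hat y+{\cal O}(r^{-1-2\sigma})$.
Lemma~\ref{comp}(i) and Gauss' theorem give
\[ \int_{K_r}W_0\,d\mu\leq\mu(K_r)
+\int_0^T(T-t)\int_{K_r}\Delta a\,d\mu\,dt+{\cal O}(r^{1-2\sigma})\,. \]
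Now apply Lemma~\ref{lapse} and let $r\to\infty$. \QED

\begin{Lemma}\label{sob}
Let $E\leq\delta$, and let $\Omega$ be the domain of a
$(\delta,1)$-chart on $M_1$. Then
$\|1-a\|_{L^6(\Omega)}\leq C\delta^{1/4}$. If $0\in I$, the same bound
holds for $1-f_0$.
\end{Lemma}
\Proof Let $\phi$ be either of the two functions. Then $0\leq\phi\leq1$,
and $\phi={\cal O}(r^{-\sigma})$ because $f_0\geq\int_0^1a\,dt$. So
$\phi\in L^6$. By the previous lemmas,
$\int\min(|\nabla\phi|,|\nabla\phi|^2)\leq C\delta$. The Sobolev
inequality for $BV$ functions on $\R^3$ gives
\[ \|\tilde\phi\|_6^4\leq C\,|D(\tilde\phi^4)|(\R^3)
\leq C\bigl(\|\tilde\phi\|_6^3\,\sqrt\delta+\delta\bigr)\,, \]
and the claim follows. \QED

\section{Estimates along Maximizing Geodesics}
In this section $[0,1]\subset I$. Along a timelike geodesic we have
$t'=w/a$. Differentiating $w=-\ov g(c',\nu)$ and using
$\ov\nabla_\nu\nu=\nabla a/a$, we also find
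$|w'|\leq w^2(|h|+|\nabla a|/a)$. A segment in $[0,1]\times M$
therefore satisfies $\int w\,ds\leq1$ and $\int a^{-1}ds\leq1$, and by
the Schwarz inequality
\begin{equation}\label{osc}
\osc\frac1w\leq2\Bigl(\int F\,ds\Bigr)^{1/2}.
\end{equation}

\begin{Lemma}\label{grad}
Let $S\subset M_0$ be locally finite, $f=\tau(S,\cdot)$ and $\eta>0$. Then
\[ \int_{M_1\cap\{f\geq\eta,\;W>4/f\}}W\,d\mu\leq\frac{CE}{\eta^2}\,. \]
Up to a null set, the domain of integration is relatively compact.
\end{Lemma}
\Proof On the second half of $c_q$ we have $\min w\leq2/f(q)$. If
$W(q)>4/f(q)$, then~\eqref{osc} shows that $\int F\,ds\geq f(q)^2/64$ on
this half. We conclude by Lemma~\ref{comp}(iii) and~\eqref{F}. The last
statement holds because $F$ tends to zero at infinity. \QED

By a {\bf null sequence} we mean a sequence of space-times with
$E\to0$. Its charts are always understood to be $(\delta,1)$-charts
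with $\delta\to0$; they exist by Theorem~\ref{ds}. We suppress the
sequence index, and write $x_t:\Omega_t\to\R^3$ for a chart on $M_t$.

\begin{Lemma}\label{typ}
Consider a null sequence, sets $A\subset M_0$ and $B\subset M_1$ of
uniformly bounded measure, and $\eta\in(0,1)$. For all pairs
$(p,q)\in A\times B$ with $\tau=\tau(p,q)\geq\eta$, except for a set of
measure $o(1)$, the maximizing geodesic satisfies uniformly
\[ \osc w=o(1)\qquad\text{and}\qquad w\leq1/\tau+o(1)\,. \]
If $B\subset\Omega_1$, we may also assume that $w=1/\tau+o(1)$.
\end{Lemma}
\Proof Let $F_1=F+W_0-1$, where we set $F_1=\infty$ on the null set on
which $f_0$ is not smooth. We apply Lemma~\ref{comp}(iii) from $p$ to
the second half of the geodesic, and from $q$ to the first half.
With~\eqref{F} and Lemma~\ref{vert}, this gives
\[ \int_A\int_B\int F_1\,ds\,d\mu\,d\mu\leq CE\,(\mu(A)+\mu(B))\,. \]
So $\int F_1\,ds=o(1)$ outside a set of pairs of measure $o(1)$. Since
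$\min w\leq1/\tau$, the first two claims follow from~\eqref{osc}.

Along the same geodesics, $(f_0\circ c)'\leq w\,(W_0+|\nabla f_0|)$
almost everywhere. We have $f_0(p)=0$ and
$|\nabla f_0|\leq(W_0-1)+\sqrt{2(W_0-1)}$. Hence
$f_0(q)\leq(\tau+o(1))\max w$. By Lemma~\ref{sob}, $f_0(q)=1-o(1)$ for
all $q\in\Omega_1$ outside a set of measure $o(1)$. This gives the
lower bound for $w$. \QED

\begin{Lemma}\label{volume}
For $A$, $B$ and $\eta$ as in Lemma~\ref{typ},
\[ \int_A\mu\{q\in B:\tau(p,q)\geq\eta\}\,d\mu(p)
\leq\frac{4\pi}3\,(1-\eta^2)^{3/2}\,\mu(A)+o(1)\,. \]
\end{Lemma}
\Proof For the non-exceptional pairs, $W(q)=w_q+o(1)$ and
$\tau w_q\leq1+o(1)$. Thus $W\tau^{-3}w_q^{-4}\geq1-o(1)$ and
$|v_q|^2\leq1-\eta^2+o(1)$. Now use Lemma~\ref{comp}(ii). \QED

Note that $A$ and $B$ need not lie in the chart domains.

\section{The Time Separation between Two Slices}
In a null sequence, two charts $x_s$ and $x_t$ with $s<t$ are called
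{\bf aligned} if
\[ \tau\bigl(x_s^{-1}(x),x_t^{-1}(y)\bigr)\longrightarrow
\tau_0\bigl((s,x),(t,y)\bigr)\qquad\text{in }L^1_{\rm loc}(\R^3\times\R^3)\,, \]
where the left side is extended by zero.

\begin{Prp}\label{two}
For any charts $x_s,x_t$ in a null sequence there are Euclidean motions
$\rho$ such that $x_s$ and $\rho\circ x_t$ are aligned.
\end{Prp}
\Proof We may assume that $s=0$ and $t=1$, and it suffices to find
$\rho$ along a subsequence. Restoring the index, we put
$u_j(x,y)=\tau(x_0^{-1}(x),x_1^{-1}(y))\in[0,1]$.

{\em Step 1: Compactness.} By Lemma~\ref{grad}, for each $x$ the
$y$-derivative of $(u_j-\eta)_+$ is the sum of a function bounded by
$C/\eta$ and a measure whose mass tends to zero uniformly in $x$. The
same is true with $x$ and $y$ exchanged. By $BV$ compactness, a
subsequence converges in $L^1_{\rm loc}$ and almost everywhere to a
function $u$ for which every $(u-\eta)_+$ is Lipschitz. In particular,
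$u$ is continuous.

Let $W$ belong to $\tau(x_0^{-1}(x),\cdot)$. Lemma~\ref{typ} shows that
\begin{equation}\label{W}
W\to1/u\qquad\text{locally in measure on }\{u>0\}\,.
\end{equation}
Together with the above decomposition of the derivative, this implies
$|\nabla_yu|^2\leq u^{-2}-1$ on $\{u>0\}$. Therefore $d=\sqrt{1-u^2}$ is
$1$-Lipschitz in $y$, and likewise in $x$. Lemma~\ref{volume} gives
\begin{equation}\label{bishop}
|\{y:d(x,y)<r\}|\leq\frac{4\pi}3\,r^3\qquad(0<r<1)\,,
\end{equation}
first on average over any ball of points $x$, and then for every $x$ by
lower semicontinuity. As $d$ is Lipschitz, the sets in~\eqref{bishop}
are bounded, locally uniformly in $x$. Hence $m(x)=\max_yu(x,y)$ exists
and is continuous.

{\em Step 2: Either $m\equiv0$ or $m\equiv1$.} Suppose that
$0<m(x_*)<1$. For small $\beta>0$ set $\eta=m(x_*)-\beta/2$, and choose
a ball $A$ around $x_*$ on which $\eta<m<\eta+\beta$. Let
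$\Psi(u)=(u-\eta)_+^2$. Choose a cutoff function
$\chi\in C_c^\infty(\R^3,[0,1])$ which equals one near all the sets
$\{u(x,\cdot)\geq\eta\}$, $x\in A$. We test Lemma~\ref{comp}(iv) for
$f=\tau(x_0^{-1}(x),\cdot)$ with $a\chi\Psi(f)$ times the characteristic
function of $\Omega_1$. This is possible by approximation because
$|\nabla f|/W\leq1$, and gives
\[ \int_{\Omega_1}\!a\chi\Psi'(f)\Bigl(W-\frac1W\Bigr)\leq
\int_{\Omega_1}\!\Psi(f)\Bigl(\frac{3a\chi}{fW}+\chi a|h|
+\chi|\nabla a|+|\nabla\chi|\Bigr)+\text{Area}(\partial\Omega_1)\,. \]
We integrate over $A$ and pass to the limit, using~\eqref{W},
Lemma~\ref{sob} and Fatou's lemma. The terms with $h$ and $\nabla a$
disappear by Lemma~\ref{lapse}, and the term with $\nabla\chi$
disappears by the choice of $\chi$. We obtain
\[ \int_A\int_{\R^3}\Psi'(u)\Bigl(\frac1u-u\Bigr)
\leq3\int_A\int_{\R^3}\Psi(u)
\leq\frac{3\beta}2\int_A\int_{\R^3}\Psi'(u)\,. \]
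The last integral is positive, so
$(\eta+\beta)^{-1}-(\eta+\beta)\leq3\beta/2$. This is false for small
$\beta$.

{\em Step 3: Identification of a nonzero limit.} If $m\equiv1$, choose
$\rho(x)$ with $d(x,\rho(x))=0$. Then $d(x,y)\leq|y-\rho(x)|$,
and~\eqref{bishop} forces
\begin{equation}\label{cone}
d(x,y)=\min\bigl(|y-\rho(x)|,1\bigr)\,.
\end{equation}
By time reversal, also $d(x,y)=\min(|x-\rho'(y)|,1)$ for some map
$\rho'$. Setting $y=\rho(x')$, we get $\rho'(y)=x'$, and thus
$|\rho(x)-\rho(x')|=|x-x'|$ whenever $|x-x'|<1$. So $\rho$ is a
Euclidean motion.

{\em Step 4: Continuity from infinity.} It remains to translate $x_1$
in such a way that the limit is nonzero. Consider the continuous
functions
\[ \theta_j(z)=\sup_{z'\in\R^3}\int_{B_1(z)}\int_{B_2(z')}u_j(x,y)\,dy\,dx\,, \]
and let $c_0=|B_1|\int_{B_1}\sqrt{1-|y|^2}\,dy$. Steps 1--3 apply to
arbitrary translates of the charts. Therefore, for any points $z_j$,
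every positive accumulation value of $\theta_j(z_j)$ is at least $c_0$.

Now fix a large $j$, and let $|z|$ be very large. Let $K\subset M$ be
the ball of radius $\frac14$ around $x_0^{-1}(z)$ in the asymptotic
coordinates. By Def.~\ref{defaf}, $\tau\geq\frac12$ between
$\{0\}\times K$ and $\{1\}\times K$. The images of $K$ under both charts
have diameter less than one and volume bounded below. Thus
$\theta_j(z)\geq c_1$ with a numerical constant $c_1>0$.

For large $j$, the function $\theta_j$ omits the value
$\frac12\min(c_0,c_1)$ and exceeds it near infinity. So it exceeds this
value at $z=0$. After translating $x_1$, we thus obtain a nonzero
limit, and~\eqref{cone} completes the proof. \QED

Arguing by contradiction, we can restate the proposition as follows.
For every $\eps>0$ there is $\delta>0$ such that, if $T=t-s\geq E/\delta$
and $x_s,x_t$ are $(\delta,T)$-charts, then after a Euclidean motion of
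$x_t$,
\begin{equation}\label{ed}
\int_{B_{T/\eps}}\int_{B_{T/\eps}}|\tau-\tau_0|\,dx\,dy\leq\eps T^7\,.
\end{equation}
Here the origin of $x_s$ can be placed anywhere.

The Minkowskian cone already exhausts the volume allowed by
Lemma~\ref{volume}. This excludes shortcuts.

\begin{Lemma}\label{short}
Let $x_s,x_t$ be aligned, $T=t-s$ and $L>0$. Let
$A\subset x_s^{-1}(B_L(y))$ and
$B\subset M_t\setminus x_t^{-1}(B_{L+T}(y))$, where $y$ and $\mu(B)$
stay bounded. Then $\int_A\int_B\tau\,d\mu\,d\mu\to0$.
\end{Lemma}
\Proof We may assume that $T=1$ and $A=x_s^{-1}(B_L(y))$. Apply
Lemma~\ref{volume} to $A$ and $B\cup x_t^{-1}(B_{L+1}(y))$. By alignment,
the second set alone gives equality in the limit. So for each $\eta>0$,
the pairs in $A\times B$ with $\tau\geq\eta$ have measure $o(1)$. \QED

\begin{Lemma}\label{trans}
Let $r<s<t$. If $x_s$ and $x_t$ are both aligned with $x_r$, they are
aligned with each other.
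\end{Lemma}
\Proof Choose motions $\rho$ such that $x_s$ and $\rho\circ x_t$ are
aligned. Take a small ball around the origin in each of the charts
$x_r$, $x_s$ and $\rho\circ x_t$. By the reverse triangle inequality,
$\tau$ is bounded away from zero on most pairs from the first and the
third ball. Lemma~\ref{short} shows that the motions $\rho$ stay
bounded. For any accumulation point $\rho_\infty$, the reverse triangle
inequality passes to the limit as
\[ \tau_0\bigl((r,x),(t,\rho_\infty^{-1}z)\bigr)\geq
\tau_0\bigl((r,x),(s,y)\bigr)+\tau_0\bigl((s,y),(t,z)\bigr)\,, \]
valid whenever both terms on the right are positive. Taking $x=y=z$
gives $\rho_\infty={\rm id}$. \QED

\section{Estimates of the Exceptional Set}
So far our statements hold for most pairs of events at a given scale.
We now construct one set of events which is good at all large scales.
We say that $p$ {\bf reaches} $M_t$ in the chart $x$ if $r=t-t(p)>0$
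and there is a compact set $A\subset\Omega$ such that
\[ x(A)\text{ lies in a ball of radius }r\,,\qquad|x(A)|\geq r^3\,,\qquad
\tau(p,\cdot)>r/10\ \text{ on }A\,. \]

\begin{Lemma}\label{prop}
There are numerical constants $\delta_0$ and $C_0$ with the following
property. Let $r\geq C_0E$, and suppose that $p$ reaches $M_{t(p)+r}$ in
some $(\delta_0,r)$-chart. If $r'\geq4r$ and $t(p)+r'\in I$, then $p$
reaches $M_{t(p)+r'}$ in every $(\delta_0,r')$-chart.
\end{Lemma}
\Proof First let $4r\leq r'\leq16r$, and put $T=r'-r\geq\frac34r'$. We
apply~\eqref{ed} to the two slices, with the origin in $x(A)$. Since
$|x(A)|\geq(T/15)^3$, there is $b\in A$ for which $\tau(b,\cdot)$ is as
close as we wish in $L^1$ to its Minkowskian counterpart, provided that
$\delta_0$ and $1/C_0$ are small. The latter exceeds $r'/10$ on a ball
of radius less than $r'$ and of volume
$\frac{4\pi}3(T^2-r'^2/100)^{3/2}>1.7\,r'^3$. As
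$\tau(p,\cdot)\geq\tau(b,\cdot)$, the claim follows in this case.

In general, $r'/r$ is a product of factors in $[4,16]$, and we iterate.
For large $C_0$, the intermediate charts exist by
Theorem~\ref{ds}. \QED

\begin{Prp}\label{good}
There are a numerical constant $C_1$ and an open set $G\subset N$ which
satisfies Theorem~\ref{main}(a) and has the following property. Let
$p\in G$, $t\in I$ and $r=|t-t(p)|\geq6C_1E$, and let $x$ be a
$(\delta_0,r/2)$-chart on $M_t$. Then there is a compact set
$A\subset\Omega$ such that $x(A)$ lies in a ball of radius $r$,
$|x(A)|\geq r^3/8$, and the time separation between $p$ and each point
of $A$ exceeds $r/20$.
\end{Prp}
We call such a set $A$ a {\bf cell} of $p$.\medskip

\Proof Let $C_1\geq C_0$ be large, and rescale so that $C_1E=1$. Call
$q$ {\em regular} if it reaches $M_{t(q)+1}$ in some
$(\delta_0,1)$-chart. Let $G^+$ consist of all $p$ with
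$t(p)+3>\sup I$, and of all $p$ for which there is a regular $q$ with
$\tau(p,q)>0$ and $t(q)<t(p)+2$. This set is open. For $t>t(p)$, the
existence of cells follows from Lemma~\ref{prop} applied to $q$. We
define $G^-$ by time reversal and set $G=G^+\cap G^-$. It suffices to
prove (a) for $G^+$, on a slice which we may take to be $M_0$, with
$[0,2]\subset I$.

Choose $(\delta,1)$-charts on $M_0$, $M_1$ and $M_2$, and tile $\R^3$ by
cubes $Q$ of a small side length $\ell$. The numerical constant $\ell$
is fixed below. After that we choose $\delta\leq\delta_0$ small and
$C_1$ large. By~\eqref{ed}, for every $Q$ there is a ball of radius
$\frac14$ in the chart $x_1$ such that at least nine tenths of its
points $q$ satisfy $\tau(x_0^{-1}(\cdot),q)\geq\frac34$ on at least half
of $Q$. By~\eqref{ed} for $M_1$ and $M_2$, at least nine tenths of its
points are regular. We pick a point $q_Q$ with both properties. The set
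$S$ of these points is locally finite, because $q_Q$ lies in the future
of a point of $x_0^{-1}(Q)$.

Let $f=\tau(\cdot,S)$ on $M_0$. Then $\{f>0\}\subset G^+$. Set
$\phi=\max(\frac14,\min(f,\frac34))$. By Lemma~\ref{grad},
\[ |D\tilde\phi|\leq C\,dy+\lambda\,, \]
where $\lambda$ is a compactly supported measure of mass at most $C$.
Since $\tilde\phi=\frac34$ on half of each cube, the potential
estimate~\cite[Lemma~7.16]{GT} gives for almost all $y\in Q$
\[ \tfrac34-\tilde\phi(y)\leq C\int_Q\frac{d|D\tilde\phi|(y')}{|y-y'|^2}
\leq C\ell+C\int_Q\frac{d\lambda(y')}{|y-y'|^2}\,. \]
We fix $\ell$ with $C\ell\leq\frac18$. Then
$|Q\cap\{\tilde\phi\leq\frac12\}|\leq C\lambda(Q)$. Hence
$\{\tilde\phi<\frac12\}$ is bounded and has volume at most $C$, and its
$|D\tilde\phi|$-measure is at most $C$ as well. By the coarea formula,
there is $s\in(\frac14,\frac12)$ such that $\Omega_0\cap\{f=s\}$ has
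area at most $C$. The compact set
$\ov{M_0\setminus\Omega_0}\cup\{f\leq s\}$ contains $M_0\setminus G^+$,
and its boundary has area at most $C=CC_1^2E^2$. \QED

In a null sequence, (a) and the isoperimetric inequality in the chart
imply that
\begin{equation}\label{most}
\mu(\Omega_t\setminus G)\to0\,.
\end{equation}

\medskip\noindent
{\em Proof of Theorem~\ref{main}.} Part (a) is contained in
Proposition~\ref{good}. For (b) and (c) we normalize $t(p)=0$ and
$T=1$. It suffices to prove the assertions for all sufficiently late
members of an arbitrary null sequence. We fix a small $\eta>0$ with
$1/\eta\in\mathbb N$.

For (c), take a cell of $p$ in $M_\eta$, center the chart there, and
align a chart on $M_1$ with it. Some point $b$ of the cell satisfies
$\tau(b,\cdot)\geq1-2\eta$ on a subset of $\Omega_1$ whose measure is
bounded below. By~\eqref{most} this subset meets $G$, which proves (c).

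We turn to (b), and write $J=J(p,q)$. Choose a chart on $M_{-1}$ in
which a cell $A$ of $p$ lies in $B_1(0)$. For each $t\in(-1,2]$ choose
charts $x_t$ aligned with it. By Lemma~\ref{trans}, any two of these
are aligned. No regularity in $t$ will be needed.

{\em Definition of $X$.} For $z\in J\cap G$, let $t^\pm(z)$ be the
multiples of $\eta$ with $\eta\leq\pm(t^\pm(z)-t(z))<2\eta$. Choose cells
$A^\pm(z)$ of $z$ in these two slices, and let $x(z)$ be the center of a
ball of radius $2\eta$ containing the image of $A^+(z)$. From now on we
use only that the images of the cells lie in balls of radius $2\eta$
and have volume at least $\eta^3/8$, and that their time separation
from $z$ exceeds $\eta/20$. The last condition is open in $z$, so the
choices can be made constant on the pieces of a countable Borel
partition. Then $X=(t,x)$ is Borel.

Only finitely many slices carry cells, and the following arguments
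apply to every sequence of points $z$. Their conclusions are therefore
uniform in $z$. As $\tau\geq1/20$ on $A\times A^+(z)$, Lemma~\ref{short}
shows that the image of $A^+(z)$ meets $B_4(0)$. So $x$ is bounded. As
$\tau\geq\eta/10$ on $A^-(z)\times A^+(z)$, the time reverse of the same
lemma shows that the image of $A^-(z)$ meets $B_{6\eta}(x(z))$. So it
lies in $B_{10\eta}(x(z))$.

{\em Time separation and causality.} If $z\leq z'$, then
$\tau\geq\tau(z,z')+\eta/10$ on $A^-(z)\times A^+(z')$. By alignment,
some pair in this product has $\tau_0>\tau(z,z')$. Since $\tau_0$ is
H\"older continuous with exponent $\frac12$ on bounded sets, we obtain
\[ \tau(z,z')\leq\tau_0(X(z),X(z'))+C\sqrt\eta\,,\qquad
|x(z)-x(z')|\leq t(z')-t(z)+C\eta\,. \]
The first inequality is trivial if $z\not\leq z'$.

Conversely, if $t^+(z)<t^-(z')$, then $\tau\leq\tau(z,z')$ on
$A^+(z)\times A^-(z')$, and alignment gives
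$\tau_0(X(z),X(z'))\leq\tau(z,z')+C\sqrt\eta$. Otherwise
$t(z')-t(z)<4\eta$, and this inequality is trivial. For small $\eta$,
we have proved~\eqref{m1} and~\eqref{m2}.

{\em Volume.} We first note that $\mu(J\cap M_t)\leq40$ for all
$t\in[0,1]$ and all late members of the sequence. Otherwise we could
choose times $t$ and subsets $B\subset J\cap M_t$ of measure $40$. Since
$\tau\geq1/20$ on $A\times B$ and $\frac{4\pi}3(t+1)^3<34$, this would
contradict Lemma~\ref{volume} after rescaling.

Now fix $t\in(2\eta,1-2\eta)$ and set
\[ L^\pm=B_{t\pm11\eta}(x(p))\cap B_{1-t\pm11\eta}(x(q))\,. \]
The slice of $J_0(X(p),X(q))$ at time $t$ lies between $L^-$ and $L^+$,
and $|L^+\setminus L^-|\leq C\eta$. Up to sets of measure $o(1)$,
\begin{equation}\label{lens}
x_t^{-1}(L^-)\subset J\cap M_t\subset x_t^{-1}(L^+)\,.
\end{equation}
Indeed, by alignment most points of $x_t^{-1}(L^-)$ lie in the future
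of a point of $A^+(p)$ and in the past of a point of $A^-(q)$. The
second inclusion is Lemma~\ref{short}, applied to $A^-(p)$ and to
$A^+(q)$.

Next we use the alignment of $x_t$ with the chart at time $t^+$. For
all $z\in J\cap G\cap M_t$ outside a set of measure $o(1)$, the function
$\tau(z,\cdot)$ on that slice is $o(1)$-close in $L^1(B_5)$ to
$\tau_0((t,x_t(z)),\cdot)$. For such $z$, the image of $A^+(z)$ must meet
the future cone of $(t,x_t(z))$, and so $|x(z)-x_t(z)|\leq4\eta$.

We combine this with~\eqref{most}, \eqref{lens} and Lemma~\ref{sob}.
It follows that the slice $M_t$ contributes at most $C\eta+o(1)$ to the
left side of~\eqref{m3}, uniformly in $\varphi$. The contributions of
all slices are uniformly bounded. Integrating over $t\in[0,1]$ and using
Fatou's lemma, we find that the left side of~\eqref{m3} is at most
$C\eta+o(1)$. Choosing $\eta$ small completes the proof. \QED

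\end{document}
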